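# Transport of vorticity by weak solutions of 2D Euler down to the exponent 4/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $4/3\le p<\infty$. We prove that if a weak solution of the Euler equations on $\mathbb T^2$ has vorticity in $L^q_tL^p_x$ with $1/p+3/q\le 3$, then the vorticity is transported by the flow. In particular it is renormalized, and all Casimirs are conserved. The best previous result required vorticity in $L^{3/2}_{t,x}$. Our condition is sharp: if $1/p+3/q>3$, there are nonzero weak solutions in this class with compact support in time. The threshold for renormalization in the scale $L^p_{t,x}$ is therefore exactly $p=4/3$.

## 1. Introduction

Let $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ and $T<\infty$. A *weak solution* of the Euler equations is a divergence-free field $u\in L^2((0,T)\times\mathbb T^2)$ such that
$$\iint u\cdot\partial_t\varphi+u\otimes u:\nabla\varphi=0$$
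for all divergence-free $\varphi\in C_c^\infty((0,T)\times\mathbb T^2)$. Its vorticity is $\omega=\operatorname{curl}u=\partial_1u_2-\partial_2u_1$. An integrable vorticity is *renormalized* if
$$\partial_th(\omega)+\operatorname{div}(u\,h(\omega))=0\tag{1.1}$$
in distributions for every bounded $h\in C^1(\mathbb R)$.

### Previous results

Eyink [E, Theorem 1] showed that for $\omega\in L^\infty_tL^p_x$, $p>4/3$, and $h$ of suitable growth, the left side of (1.1) equals $-Z_h(\omega)$. Here $Z_h$ is the limiting flux of $h(\omega)$ to small scales. He proved that $Z_h=0$ for the DiPerna–Majda solutions with $p\ge2$ [E, Theorem 2]. By the DiPerna–Lions theory [DL], all weak solutions are renormalized when $p\ge2$; see [LMN]. For $p<2$, renormalization was then proved for special solutions, such as vanishing viscosity limits [CrS].

Bruè, Colombo and Kumar [BCK1] constructed nonconservative solutions with $\omega\in C_tL^p_x$ for $p$ slightly larger than $1$. They asked for the threshold for renormalization in $L^\infty_tL^p_x$, with $3/2$ as a candidate (see also the discussion in [Hu]). To my knowledge, the best results for arbitrary solutions are the following.

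* R. Colombo and Sorella [CoS, Corollary 1.3] prove renormalization for $\omega\in L^\infty_tL^{3/2}_x$.
* Huysmans [Hu, Theorem 1.2] proves renormalization and energy conservation for $\omega\in L^{3/2}_{t,x}$. He leaves the sharp time integrability open.

Both results are consequences of uniqueness theorems for the linear transport equation. For velocities in $W^{1,p}$ and densities in $L^p$, linear uniqueness is false when $p<3/2$ [BCK2].

### New results

If $\omega\in L^1_tL^p_x$ with $1<p<\infty$, then $u\in L^1_tW^{1,p}_x$. By [DL], $u$ then has a regular Lagrangian flow $X$. This means that for a.e. $a$, the curve $t\mapsto X_t(a)$ is an absolutely continuous integral curve of $u$ starting at $a$, and that each $X_t$ preserves Lebesgue measure and is invertible up to null sets.

**Theorem A.** *Let $4/3\le p<\infty$ and $1\le q\le\infty$ satisfy*
$$\frac1p+\frac3q\le3.$$
*Let $u$ be a weak solution with $\omega\in L^q(0,T;L^p(\mathbb T^2))$. Then there is $\omega_0\in L^p(\mathbb T^2)$ such that $\omega(t)=\omega_0\circ X_t^{-1}$ for a.e. $t$. After modification on a null set of times, the following hold.*

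1. *$\omega\in C([0,T];L^p)$, and each $\omega(t)$ is equimeasurable with $\omega_0$.*
2. *Equation (1.1) holds for every Borel $h$ with $(1+|u|)h(\omega)\in L^1_{t,x}$.*
3. *If $p\ge3/2$, the kinetic energy is constant.*

**Theorem B.** *Let $1\le p,q<\infty$ and $1/p+3/q>3$. There is a weak solution $u\in L^q_tW^{1,p}_x$, compactly supported in $(0,T)\times\mathbb T^2$, with $\omega\not\equiv0$. It is not renormalized and does not conserve energy.*

These theorems have the following consequences.

* Eyink's defect $Z_h$ vanishes in the entire range $p>4/3$ of his Theorem 1, for every $h$ allowed there. The integrability required in part 2 follows from [E, Lemma 1].
* The threshold for renormalization in $L^\infty_tL^p_x$ is at most $4/3$, so it is not $3/2$.
* All weak solutions with $\omega\in L^p_{t,x}$ are renormalized if and only if $p\ge4/3$.
* For each $p\in[4/3,\infty)$, the exact time exponent for renormalization is $q=3p/(3p-1)$. For $p\ge3/2$ it is also the exact time exponent for energy conservation. For example, the sharp classes with $p=3/2$ and $p=2$ are $L^{9/7}_tL^{3/2}_x$ and $L^{6/5}_tL^2_x$.

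We do not determine the threshold in $L^\infty_tL^p_x$, which may lie below $4/3$. Sharpness refers to the velocity formulation: we do not claim that $u\omega\in L^1_{t,x}$ in Theorem B.

**Remark.** Theorem A also covers the vorticity formulation used in [E, CoS, Hu]. Suppose that $\omega\in L^{4/3}_{t,x}$, that $u$ is its mean-zero Biot–Savart velocity, that $u\omega\in L^1_{t,x}$, and that $\partial_t\omega+\operatorname{div}(u\omega)=0$. Integration in time gives $\omega=\operatorname{div}F$ with $F\in L^\infty_tL^1_x$. By Bernstein's inequality, the Littlewood–Paley pieces of $u$ satisfy
$$\|\Delta_ju\|_2\le C\min\{2^j\|F\|_1,\ 2^{-j/2}\|\omega\|_{4/3}\}.$$
Summing gives $\|u\|_2^2\le C\|F\|_1^{2/3}\|\omega\|_{4/3}^{4/3}$. Hence $u\in L^2_{t,x}$, and identity (4.2) below shows that $u$ is a weak solution.

### Method

We blow up the solution around a typical trajectory. Let $\mu$ be the time integral of the squared velocity fluctuation in a frame that moves with the fluid. Because the nonlinearity is a double divergence, the change of $\int\omega\phi$ in this frame is bounded by $\int\mu|\nabla^2\phi|$. This is the information that the linear theory does not use.

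We do not estimate $\|\mu\|_1$. Instead we dominate $\mu$ by $\sigma H_\sigma^2$, where $H_\sigma$ is a fractional maximal function of $\sigma$, and use test functions whose Hessian vanishes where $H_\sigma$ is large. The result is a sublinear inequality for $\|\sigma\|_1$, which forces $\sigma$ to be small.

Several ingredients have precedents. Test functions that avoid a concentration set appear in the concentration-cancellation argument of DiPerna and Majda [DM]. Huysmans [Hu] builds first-order test functions by averaging over good spheres. We use Hedberg's summation argument [He], the Lusin–Lipschitz approach to flows [CDL], and a Campanato-type iteration. Blow-up and maximal functions along trajectories appear in [V, Y].

Theorem B uses the temporally intermittent convex integration scheme of Cheskidov and Luo [CL], who obtained the case $q=1$. Its range of exponents is the formal limit, as the dissipation exponent tends to $3/2$, of a range found by Du and Li [DuL] for hyperdissipative Navier–Stokes. The main novelty of this paper is Theorem A.

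### Conventions

We write $v^\perp=(-v_2,v_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $B_r=B_r(0)$. The Hardy–Littlewood maximal operator in space is $\mathcal M$. Functions on $\mathbb T^2$ are identified with periodic functions on $\mathbb R^2$.

Since $T<\infty$, it suffices to prove Theorem A when
$$\frac1p+\frac3q=3,\qquad\text{so that}\quad 1<q\le\tfrac43\le p.\tag{1.2}$$
We assume (1.2) in Sections 2–4. There, constants $C$ depend only on $p$ unless indicated otherwise.

## 2. Two elementary lemmas

**Lemma 1 (flattening).** *Let $\ell>0$, and let $G\subset\mathbb R^2$ be a countable union of open discs whose radii sum to at most $\ell/14$. Let $\phi\in C_c^\infty(\mathbb R^2)$ and $L=\|\nabla^2\phi\|_\infty$. There is $\tilde\phi\in W^{2,\infty}(\mathbb R^2)$, supported within distance $\sqrt2\,\ell$ of $\operatorname{supp}\phi$, such that*
$$\|\tilde\phi-\phi\|_\infty\le C\ell^2L,\qquad\|\nabla^2\tilde\phi\|_\infty\le CL,\qquad\nabla^2\tilde\phi=0\ \text{ on }G.$$

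*Proof.* For $s\in[0,\ell)^2$, let $\Gamma_s$ be the union of the lines
$$x_1\in s_1+\ell\mathbb Z,\qquad x_2\in s_2+\ell\mathbb Z,\qquad x_1+x_2\in s_1+s_2+\ell\mathbb Z.$$
These lines triangulate the plane. A disc of radius $\rho$ meets $\Gamma_s$ for a proportion at most $(4+2\sqrt2)\rho/\ell\le7\rho/\ell$ of the shifts $s$. Hence $S=\{s:\Gamma_s\cap G=\emptyset\}$ has measure at least $\ell^2/2$.

Let $\phi_s$ be the continuous piecewise affine interpolant of $\phi$ on this triangulation. Taylor's formula gives $|\phi_s-\phi|\le C\ell^2L$ and $|\nabla\phi_s-\nabla\phi|\le C\ell L$ on each triangle. The jumps of $\nabla\phi_s$ are therefore at most $C\ell L$. Thus, as measures,
$$|\nabla^2\phi_s|\le C\ell L\,\mathcal H^1|_{\Gamma_s}.$$
The average of $\mathcal H^1|_{\Gamma_s}$ over all $s\in[0,\ell)^2$ is $(2+\sqrt2)/\ell$ times Lebesgue measure. So $\tilde\phi=|S|^{-1}\int_S\phi_s\,ds$ has all the stated properties. ∎

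**Lemma 2.** *Let $1<\nu<q$. Let $\Lambda,N\ge0$ be functions on $B_1$, with $\Lambda\in L^p$ and $|\{N>\lambda\}|\le S/\lambda$ for all $\lambda>0$. Then*
$$\int_{B_1}\min\{\Lambda^{4/3},\ \Lambda^\nu N^{4-3\nu}\}\le C_\nu\|\Lambda\|_p^q\,S^{1-q/p}.$$

*Proof.* Put $P=\|\Lambda\|_p$; we may assume $P,S>0$. By Hölder's inequality,
$$\int_{N>\lambda}\Lambda^{4/3}\le P^{4/3}(S/\lambda)^{1-4/(3p)}.$$
Let $k=(4-3\nu)/(1-\nu/p)$. By (1.2), the condition $\nu<q$ gives $k>1$. Hence $\int_{N\le\lambda}N^k\le C_\nu S\lambda^{k-1}$, and
$$\int_{N\le\lambda}\Lambda^\nu N^{4-3\nu}\le C_\nu P^\nu\lambda^{4-3\nu}(S/\lambda)^{1-\nu/p}.$$
Choose $\lambda$ so that $P=\lambda^3(S/\lambda)^{1/p}$. Both bounds then become constant multiples of $\lambda^3S$, which equals $P^qS^{1-q/p}$ by (1.2). ∎

## 3. Reduction to a single trajectory

Let $u$ be as in Theorem A, and fix Borel representatives of $u$ and $\nabla u$. Given a label $a$, let $\gamma(t)$ be a lift of $X_t(a)$ to $\mathbb R^2$. Set
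$$A(t)=\nabla u(t,\gamma(t)),\qquad U_r(t,y)=\frac{u(t,\gamma(t)+ry)-\dot\gamma(t)}r.$$

**Lemma 3.** *For a.e. $a$, we have $A\in L^q(0,T)$ and*
$$\lim_{r\to0}\|U_r-A(t)y\|_{L^q(0,T;W^{1,p}(B_2))}=0.\tag{3.1}$$

*Proof.* The map $(t,a)\mapsto(t,X_t(a))$ preserves measure. So for a.e. $a$ we have $A\in L^q$, the point $X_t(a)$ is a Lebesgue point of $u(t)$ for a.e. $t$, and
$$\int_0^T(\mathcal M|\nabla u|)(t,X_t(a))\,dt<\infty.$$
Let $F_L$ be the set of such $a$ for which this integral is at most $L$. At Lebesgue points we have the standard inequality
$$|u(x)-u(x')|\le C\operatorname{dist}(x,x')\big(\mathcal M|\nabla u|(x)+\mathcal M|\nabla u|(x')\big).$$
Gronwall's lemma gives, with $K=e^{2CL}$,
$$\operatorname{dist}(a,a')\le K\operatorname{dist}(X_t(a),X_t(a'))\qquad(a,a'\in F_L,\ 0\le t\le T).\tag{3.2}$$

For $f\in L^q_tL^p_x$, define
$$f^*(a)=\sup_{0<r<1/2}r^{-2/p}\big\|\,\|f(t)\|_{L^p(B_r(X_t(a)))}\big\|_{L^q_t}.$$
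We claim that
$$|F_L\cap\{f^*>\lambda\}|\le CK^2\lambda^{-p}\|f\|^p_{L^q_tL^p_x}.\tag{3.3}$$
For each $a$ in this set, choose a radius $r_a$ witnessing $f^*(a)>\lambda$. Vitali's lemma gives disjoint balls $B_{Kr_i}(a_i)$ in $\mathbb T^2$ whose fivefold enlargements cover the set. By (3.2), the balls $B_{r_i}(X_t(a_i))$ are disjoint for every $t$. Let $f_i(t)$ be the $L^p$ norm of $f(t)$ on the $i$-th of these balls. Since $q\le p$, Minkowski's inequality gives
$$\lambda^p\sum_ir_i^2\le\sum_i\|f_i\|_{L^q_t}^p\le\Big\|\Big(\sum_if_i^p\Big)^{1/p}\Big\|_{L^q_t}^p\le\|f\|^p_{L^q_tL^p_x}.$$
This proves (3.3).

Now let
$$m(r,a)=r^{-2/p}\big\|\,\|\nabla u(t)-A(t)\|_{L^p(B_r(\gamma(t)))}\big\|_{L^q_t}.$$
If $g$ is continuous on $[0,T]\times\mathbb T^2$ and $f=\nabla u-g$, then
$$\limsup_{r\to0}m(r,a)\le f^*(a)+C\|f(t,X_t(a))\|_{L^q_t}.$$
As $g\to\nabla u$ in $L^q_tL^p_x$, both terms tend to zero in measure on each $F_L$. Hence $m(r,a)\to0$ for a.e. $a$. This controls the gradient in (3.1).

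For a.e. $t$, the Lebesgue point property gives
$$\int_{B_1}(U_r-Ay)\,dy=\int_0^1\!\int_{B_1}\big(\nabla u(t,\gamma+sry)-A\big)y\,dy\,ds.$$
The $L^q_t$ norm of the right side is at most $C\sup_{\rho\le r}m(\rho,a)$. Poincaré's inequality completes the proof. ∎

The main step is the following statement, proved in Section 4.

**Proposition 4.** *If $A\in L^q(0,T)$ and (3.1) holds, then $\alpha=A_{21}-A_{12}$ is a.e. equal to a constant.*

*Proof of Theorem A.* We have $\alpha(t)=\omega(t,X_t(a))$. By Lemma 3, Proposition 4 and Fubini's theorem, there is a measurable $\omega_0$ such that $\omega(t)\circ X_t=\omega_0$ for a.e. $t$. Measure preservation gives $\omega_0\in L^p$ and equimeasurability.

The curve $t\mapsto\omega_0\circ X_t^{-1}$ has constant $L^p$ norm. It is weakly continuous, since its pairing with a continuous $\Phi$ is $\int\omega_0\,\Phi(X_t)$. Hence it is strongly continuous. This proves part 1.

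For $h$ as in part 2 and $\Phi\in C_c^\infty((0,T)\times\mathbb T^2)$,
$$\iint h(\omega)(\partial_t+u\cdot\nabla)\Phi=\int h(\omega_0(a))\int_0^T\frac d{dt}\Phi(t,X_t(a))\,dt\,da=0.$$

Finally, a weak solution $u\in C_tL^2_x$ with $\omega\in L^\infty_tL^{3/2}_x$ conserves energy [CFLS]. The mean of $u$ is constant in time, so part 1 gives these hypotheses when $p\ge3/2$. ∎

## 4. Proof of Proposition 4

It suffices to prove the claim on each interval $(t_0,t_0+\tau)$ on which $\int|A|\le1/20$, where $|A|$ is the operator norm. Replacing $u$ by $\tau u(t_0+\tau t,x)$, we may assume that
$$T=1,\qquad\int_0^1|A|\,dt\le\frac1{20}.$$

### 4.1. The excess and the moving frame

Fix a radial $\eta\in C_c^\infty(B_1)$ with $\eta\ge0$ and $\int\eta=1$. Put
$$\eta_\rho=\rho^{-2}\eta(\cdot/\rho),\qquad K(y)=\frac{y^\perp}{2\pi|y|^2},\qquad K_\rho=K-K*\eta_\rho.$$
By Newton's theorem, $K_\rho$ is compactly supported in $B_\rho$. It is odd and integrable, and $K_\rho=\rho^{-1}K_1(\cdot/\rho)$. The difference $K_\rho-K_{\rho/2}$ is smooth. For divergence-free $V\in W^{1,1}_{\rm loc}(\mathbb R^2)$, the identity $\Delta V=\nabla^\perp\operatorname{curl}V$ gives
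$$V=V*\eta_\rho+(\operatorname{curl}V)*K_\rho.\tag{4.1}$$
For divergence-free $V\in W^{1,4/3}_{\rm loc}\subset L^4_{\rm loc}$ and a test function $\psi$, we also have
$$\int(\operatorname{curl}V)\,V\cdot\nabla\psi=-\int V\otimes V:\nabla\nabla^\perp\psi.\tag{4.2}$$
This follows from $\operatorname{div}(V\otimes V)=\nabla|V|^2/2+(\operatorname{curl}V)V^\perp$.

For a vector field $V\in L^1(B_2)$, define
$$[V]=\sup\Big\{\int V\cdot\varphi:\ \varphi\in C_c^\infty(B_2;\mathbb R^2),\ \|\nabla^2\varphi\|_\infty\le1\Big\}.$$
Then $[V]\le C\|V\|_{L^1(B_2)}$. Let $\Pi V$ be the first-order Taylor polynomial of $V*\eta$ at $0$. The linear map $\Pi$ fixes affine fields and preserves the divergence-free condition. The coefficients of $\Pi V$ are bounded by $C[V]$. Consequently
$$[V-\Pi V]\le C[V-\ell]\qquad\text{for every affine field }\ell.\tag{4.3}$$

Define
$$\varepsilon(r)=r+\|U_r-Ay\|_{L^q_tW^{1,p}(B_2)},\qquad E(r)=\Big(\int_0^1[U_r-\Pi U_r]^2\,dt\Big)^{1/2}.$$
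By hypothesis, $\varepsilon(r)\to0$. The *excess* $E(r)$ is finite for each $r$, because $u\in L^2_{t,x}$ and $\Pi$ fixes constants.

Fix a small $r$. Write $\varepsilon=\varepsilon(r)\le1$, $E=E(r)$, and
$$\Pi U_r=b_r(t)+A_r(t)y,\qquad w=U_r-\Pi U_r,\qquad\alpha_r(t)=\operatorname{curl}\Pi U_r.$$
Then
$$\|w\|_{L^q_tW^{1,p}(B_2)}+\|b_r\|_{L^q}+\|A_r-A\|_{L^q}\le C\varepsilon.\tag{4.4}$$

Let $Y_t(z)=c(t)+M(t)z$ be the flow of $\Pi U_r$, with $Y_0=\mathrm{id}$. For small $r$ we have $\int_0^1(|b_r|+|A_r|)\le1/10$. Hence $\det M=1$, $|M^{\pm1}|\le e^{1/10}$ and $|c|\le e^{1/10}/10$. In particular,
$$Y_t(B_1)\subset B_{3/2},\qquad Y_t^{-1}(B_{1/10})\subset B_{1/4}.\tag{4.5}$$
For $z\in B_1$, define
$$\zeta(t,z)=(\operatorname{curl}w)(t,Y_tz),\qquad\bar\zeta(z)=\int_0^1|\zeta(t,z)|\,dt,\qquad\mu(z)=\int_0^1|w(t,Y_tz)|^2\,dt.$$
Extend these functions by zero outside $B_1$. Then $\mu\in L^1$ and
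$$\|\zeta\|_{L^q_tL^p_z}+\|\bar\zeta\|_p\le C\varepsilon.$$

The next lemma is the only place where the Euler equations are used.

**Lemma 5.** *There is a set $\mathcal T\subset(0,1)$ of full measure such that, for all $s,t\in\mathcal T$ and all $\phi\in W^{2,\infty}$ compactly supported in $B_1$,*
$$\Big|\int\big(\alpha_r(t)+\zeta(t)-\alpha_r(s)-\zeta(s)\big)\phi\,dz\Big|\le C\int\mu\,|\nabla^2\phi|\,dz.\tag{4.6}$$

*Proof.* Test the equation with fields of the form $\nabla^\perp\Phi$. This shows that $\omega\in W^{1,1}(0,1;H^{-4}(\mathbb T^2))$ and that, for a.e. $t$,
$$\langle\partial_t\omega,\Phi\rangle=-\int u\otimes u:\nabla\nabla^\perp\Phi=\int\omega\,u\cdot\nabla\Phi.$$
The second equality is (4.2) at a fixed time. Let $\mathcal T$ be the set of times at which $\dot\gamma$ exists, $u(t)\in W^{1,p}$ is divergence free, and $\operatorname{curl}u(t)$ agrees with the continuous representative of $\omega$ in $H^{-4}$.

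Suppose first that $\phi$ is smooth. Put $\psi(t,y)=\phi(Y_t^{-1}y)$, so that $(\partial_t+\Pi U_r\cdot\nabla)\psi=0$. Let $\Phi(t,\cdot)$ be the periodization of $x\mapsto\psi(t,(x-\gamma(t))/r)$. Then $\Phi\in W^{1,1}(0,1;H^4)$, so $\langle\omega,\Phi\rangle$ is absolutely continuous and obeys the product rule. Changing variables, we obtain for a.e. $t$
$$\begin{aligned}
r^{-2}\frac d{dt}\langle\omega,\Phi\rangle&=\int(\operatorname{curl}U_r)(\partial_t+U_r\cdot\nabla)\psi\,dy\\
&=\int(\alpha_r+\operatorname{curl}w)\,w\cdot\nabla\psi\,dy=-\int w\otimes w:\nabla\nabla^\perp\psi\,dy.
\end{aligned}$$
The last step uses $\operatorname{div}w=0$ and (4.2). Since $Y_t$ is affine, the last integral is bounded by $C\int|w(t,Y_tz)|^2|\nabla^2\phi(z)|\,dz$. For $t\in\mathcal T$ we have $r^{-2}\langle\omega,\Phi\rangle=\int(\alpha_r+\zeta)\phi\,dz$. Integration in time gives (4.6).

The general case follows by mollifying $\phi$ and using dominated convergence. ∎

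### 4.2. Majorants and adapted test functions

Let $d(z)=1-|z|$. For a nonzero $\sigma\in L^1(B_1)$ with $\sigma\ge0$, extended by zero, write $\sigma(B)=\int_B\sigma$. Define
$$H_\sigma(z)=\sup_{\rho>0}\frac{\sigma(B_\rho(z))}\rho,\qquad H_{\sigma,R}(z)=\sup_{\rho\ge R}\frac{\sigma(B_\rho(z))}\rho.$$
The function $H_\sigma$ is finite a.e., and on $B_1$ we have
$$H_\sigma\ge\tfrac12\|\sigma\|_1,\qquad0<H_{\sigma,R}\le\min\{H_\sigma,\ \|\sigma\|_1/R\}.\tag{4.7}$$
We call $\sigma$ a *majorant* if
$$d^8\mu\le\sigma H_\sigma^2\quad\text{a.e. in }B_1.$$
By (4.7), $\mu+1$ is a majorant.

**Lemma 6.** *There is an absolute constant $\delta_0>0$ with the following property. Let $\sigma$ be a majorant, $z\in B_1$, $0<R\le d(z)/4$ and $B=B_{2R}(z)$. Put*
$$Q=d(z)^{-8}R^{-3}H_{\sigma,R}(z)^2\,\sigma(B).$$
*Let $\phi\in C_c^\infty(B_R(z))$ satisfy $\|\nabla^2\phi\|_\infty\le R^{-3}$.*

*(a) For each $0<\delta\le\delta_0$ there is $\tilde\phi\in W^{2,\infty}$, compactly supported in $B$, such that*
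$$\int\tilde\phi=\int\phi,\qquad\|\tilde\phi-\phi\|_\infty\le\frac{C\delta^2}R,\qquad\int\mu|\nabla^2\tilde\phi|\le C\delta^{-2}Q.$$

*(b) Suppose that $\int\phi=0$ and $t\in\mathcal T$. With $P=R^{-1}\int_B|\zeta(t)|$,*
$$\Big|\int\zeta(t)\phi\Big|\le\frac CR\int_B\bar\zeta+C\min\{P,\sqrt{PQ}\}.$$

*Proof.* (a) Let $\delta\le1/2$ and $\lambda=210\,H_{\sigma,R}(z)/\delta$. For each $y\in B$ with $H_\sigma(y)>\lambda$, choose $\rho_y$ with $\sigma(B_{\rho_y}(y))>\lambda\rho_y$. We must have $\rho_y<R$. Indeed, otherwise $B_{\rho_y}(y)\subset B_{3\rho_y}(z)$, and the latter disc has mass at most $3\rho_yH_{\sigma,R}(z)\le\lambda\rho_y$.

All these discs therefore lie in $B_{3R}(z)$. By Vitali's lemma, $B\cap\{H_\sigma>\lambda\}$ is contained in a countable union $G$ of open discs whose radii sum to at most
$$\frac{5\sigma(B_{3R}(z))}\lambda\le\frac{15R\,H_{\sigma,R}(z)}\lambda=\frac{\delta R}{14}.$$
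On $B$ we have $d\ge d(z)/2$. Hence $\mu\le Cd(z)^{-8}\lambda^2\sigma$ a.e. on $B\setminus G$. Lemma 1 with $\ell=\delta R$ now gives a function $\tilde\phi$, compactly supported in $B$, that satisfies the two inequalities.

To correct its integral, apply the same construction to $\chi=c_0R^{-1}\eta((\cdot-z)/R)$, where $c_0=\|\nabla^2\eta\|_\infty^{-1}$. For $\delta\le\delta_0$ with $\delta_0$ small, we get $\int\tilde\chi\ge c_0R/2$. Since $|\int(\tilde\phi-\phi)|\le C\delta^2R$, it suffices to subtract from $\tilde\phi$ a multiple of $\tilde\chi$ with coefficient $O(\delta^2)$. This preserves both inequalities.

(b) We have $\|\phi\|_\infty+\|\tilde\phi\|_\infty\le C/R$. In particular $|\int\zeta(t)\phi|\le CP$, which proves the claim when $Q\ge\delta_0^4P$.

Otherwise, apply (4.6) to $\tilde\phi$. The terms containing $\alpha_r$ vanish, because $\int\tilde\phi=0$. Averaging over $s$ gives
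$$\Big|\int\zeta(t)\phi\Big|\le C\delta^2P+\frac CR\int_B\bar\zeta+C\delta^{-2}Q.$$
Take $\delta=(Q/P)^{1/4}$, or let $\delta\to0$ if $Q=0$. ∎

### 4.3. There is a small majorant

**Lemma 7.** *Every majorant $\sigma$ satisfies*
$$\int_{B_1}\frac{d^8\mu}{H_\sigma^2}\le C\,\frac{(E+\varepsilon)^2}{\|\sigma\|_1^2}+C\varepsilon^q\|\sigma\|_1^{1-q/p}.\tag{4.8}$$

*Proof.* Write $H=H_\sigma$, $N=\mathcal M\sigma$ and $\Lambda(t,\cdot)=\mathcal M|\zeta(t)|$. For $z\in B_1$, put $R_j=2^{-j}d(z)/4$ for $j\ge0$. By (4.1) and Lebesgue differentiation, for a.e. $(t,z)$,
$$w(t,Y_tz)=(w(t)*\eta_{R_0/2})(Y_tz)+\sum_{j\ge0}\int\zeta(t,z')\phi_j(z')\,dz',\tag{4.9}$$
where
$$\phi_j(z')=(K_{R_j/2}-K_{R_j/4})\big(M(t)(z-z')\big).$$
By (4.5) and the definition of $[\,\cdot\,]$, the first term of (4.9) is at most $Cd(z)^{-4}[w(t)]$ in absolute value.

Each component of $\phi_j$ belongs to $C_c^\infty(B_{R_j}(z))$, has integral zero, and has Hessian bounded by $CR_j^{-3}$. So Lemma 6(b) applies to a fixed multiple of it. The dependence of $\phi_j$ on $t$ is harmless, since at each $t\in\mathcal T$ that lemma holds for all test functions.

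The terms containing $\bar\zeta$ sum to at most $CJ(z)$, where
$$J(z)=\int_{B_1}\frac{\bar\zeta(z')}{|z-z'|}\,dz'.$$
Since $|z|^{-1}\in L^{4/3}(B_2)$, Young's inequality gives $\|J\|_{L^2(B_1)}\le C\|\bar\zeta\|_{4/3}\le C\varepsilon$.

For the remaining terms, fix $0<\beta\le1$ and evaluate all functions at $(t,z)$. At scale $R$ we have $P\le CR\Lambda$ and
$$\sigma(B_{2R}(z))\le C\min\{RH,\,R^2N\}\le CR^{2-\beta}H^\beta N^{1-\beta}.$$
Therefore
$$\min\{P,\sqrt{PQ}\}\le Cd^{-4}\min\big\{R\Lambda,\ R^{-\beta/2}H^{1+\beta/2}\Lambda^{1/2}N^{(1-\beta)/2}\big\}.$$
For $a,b\ge0$, splitting the sum where the two terms agree gives
$$\sum_j\min\{aR_j,\ bR_j^{-\beta/2}\}\le C_\beta\,a^{\beta/(2+\beta)}b^{2/(2+\beta)}.$$
So the remaining terms sum to at most
$$C_\beta\,d^{-4}H\,\Lambda^{\frac{1+\beta}{2+\beta}}N^{\frac{1-\beta}{2+\beta}}=C_\beta\,d^{-4}H\big(\Lambda^\nu N^{4-3\nu}\big)^{1/2},\qquad\nu=\frac{2(1+\beta)}{2+\beta}.$$
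As $\beta$ ranges over $(0,1]$, the exponent $\nu$ ranges over $(1,4/3]$. Use this bound once with exponent $4/3$ and once with $\nu=(1+q)/2$. We obtain
$$d^8|w(t,Y_tz)|^2\le C[w(t)]^2+CJ^2+CH^2\min\{\Lambda^{4/3},\ \Lambda^\nu N^{4-3\nu}\}.$$

Divide by $H^2$ and integrate in $z$ and $t$. For the first two terms, use $H\ge\|\sigma\|_1/2$. For the last term, apply Lemma 2 at each time, together with the maximal inequalities
$$\|\Lambda(t)\|_p\le C\|\zeta(t)\|_p,\qquad|\{N>\lambda\}|\le C\|\sigma\|_1/\lambda.$$
This gives (4.8). ∎

**Lemma 8.** *There is a majorant with $\|\sigma\|_1^3\le C(E+\varepsilon)^2$.*

*Proof.* If $\sigma$ is a majorant, put
$$\sigma^+=\tfrac12\sigma+4d^8\mu H_\sigma^{-2}.$$
Then $H_{\sigma^+}\ge H_\sigma/2$, so $\sigma^+$ is also a majorant.

Suppose that $\|\sigma\|_1^3>L(E+\varepsilon)^2$, where $L$ is a constant to be chosen. Since $\varepsilon\le1$,
$$\varepsilon^q\|\sigma\|_1^{-q/p}\le L^{-q/(3p)}\varepsilon^{q-2q/(3p)}\le L^{-q/(3p)}.$$
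Lemma 7 then gives
$$\|\sigma^+\|_1\le\big(\tfrac12+CL^{-1}+CL^{-q/(3p)}\big)\|\sigma\|_1\le\tfrac34\|\sigma\|_1,$$
provided $L=L(p)$ is large enough.

Start from $\mu+1$ and iterate $\sigma\mapsto\sigma^+$. Because $\varepsilon>0$, after finitely many steps we reach a majorant with $\|\sigma\|_1^3\le L(E+\varepsilon)^2$. ∎

We use this majorant in Lemma 6 with $z=0$ and $R=1/4$. By (4.7), $Q\le C\|\sigma\|_1^3\le C(E+\varepsilon)^2$. This has two consequences.

First, let
$$D(t)=\sup\Big\{\int\zeta(t)\phi:\ \phi\in C_c^\infty(B_{1/4}),\ \int\phi=0,\ \|\nabla^2\phi\|_\infty\le1\Big\}.$$
Lemma 6(b) gives $D(t)\le C\varepsilon+C(E+\varepsilon)\|\zeta(t)\|_1^{1/2}$. Hence
$$\|D\|_{L^2(0,1)}\le C\varepsilon+C\varepsilon^{1/2}E.\tag{4.10}$$

Second, apply Lemma 6(a) with $\delta=\delta_0$ to a fixed $\phi$ with nonzero integral, and insert $\tilde\phi$ in (4.6). For $s,t\in\mathcal T$ this gives
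$$|\alpha_r(t)-\alpha_r(s)|\le C\big(\|\zeta(t)\|_1+\|\zeta(s)\|_1+(E+\varepsilon)^2\big).$$
By (4.4), it follows that
$$\int_0^1\!\!\int_0^1|\alpha(t)-\alpha(s)|\,ds\,dt\le C\big(\varepsilon(r)+E(r)^2\big).\tag{4.11}$$

### 4.4. Decay of the excess

It remains to show that $E(r)\to0$ along a sequence of radii. For $0<\theta\le1/40$, write $V^\theta(y)=\theta^{-1}V(\theta y)$. Then $U_{\theta r}=(U_r)^\theta$, which differs from $w^\theta$ by an affine field.

Fix $t\in\mathcal T$, and split $w=w(t)$ by (4.1):
$$w=w'+w'',\qquad w'=w*\eta_{1/20},\qquad w''=(\operatorname{curl}w)*K_{1/20}.$$
On $B_1$ we have $|\nabla^2w'|\le C[w]$. So if $\ell$ is the first-order Taylor polynomial of $w'$ at $0$, then
$$[(w'-\ell)^\theta]\le C\theta[w].$$

Next, let $\varphi\in C_c^\infty(B_2;\mathbb R^2)$ satisfy $\|\nabla^2\varphi\|_\infty\le1$. Then
$$\int(w'')^\theta\cdot\varphi=\int(\operatorname{curl}w)\,\psi,\qquad\psi(y')=\theta^{-1}\int K_{1/20}(\theta y-y')\cdot\varphi(y)\,dy.$$
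The function $\psi$ belongs to $C_c^\infty(B_{1/10})$, has integral zero, and satisfies $\|\nabla^2\psi\|_\infty\le C_\theta$. By (4.5), $\psi\circ Y_t$ is supported in $B_{1/4}$, and the integral above equals $\int\zeta(t)\,\psi\circ Y_t$. Hence
$$[(w'')^\theta]\le C_\theta D(t).$$

Combining these two bounds with (4.3) and (4.10), we get
$$E(\theta r)\le\big(C\theta+C_\theta\,\varepsilon(r)^{1/2}\big)E(r)+C_\theta\,\varepsilon(r).$$
Fix $\theta$ so that $C\theta\le1/4$. Since $\varepsilon(r)\to0$, there is $r_0>0$ such that
$$E(\theta r)\le\tfrac12E(r)+C_\theta\,\varepsilon(r)\qquad(0<r\le r_0).$$
As $E(r_0)<\infty$, it follows that $E(\theta^kr_0)\to0$. Taking $r=\theta^kr_0$ in (4.11) shows that $\alpha$ is a.e. constant. This proves Proposition 4 and completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

Now let $1/p+3/q>3$. By scaling, take $T=1$. We can fix $\beta\in(0,3)$ such that
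$$\beta\Big(\frac1q-\frac12\Big)>\frac32-\frac1p.\tag{5.1}$$

We write $\equiv$ for equality of vector fields modulo spatial gradients, and $\mathbb P$ for the Leray projection. For a mean-zero vector field $f$, put
$$\mathcal Rf=\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^{T}-(\operatorname{div}\Delta^{-1}f)I.$$
This matrix is symmetric, $\operatorname{div}\mathcal Rf=f$, and $\|\mathcal Rf\|_2\le C\|f\|_{H^{-1}}$.

A *Reynolds pair* is a smooth pair $(u,R)$, compactly supported in $(\frac14,\frac34)\times\mathbb T^2$, such that $u$ is divergence free with zero spatial mean, $R$ is a symmetric matrix field, and
$$\partial_tu+\operatorname{div}(u\otimes u)\equiv\operatorname{div}R.$$

**Lemma 9.** *There is an absolute constant $C_0$ with the following property. For every Reynolds pair $(u,R)$ and every $\delta>0$, there is a Reynolds pair $(u+w,R')$ with*
$$\|w\|_{L^2_{t,x}}^2\le C_0\big(\|R\|_{L^1_{t,x}}+\delta\big),\qquad\|w\|_{L^q_tW^{1,p}_x}+\|R'\|_{L^1_{t,x}}\le\delta.$$

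*Proof.* **Amplitudes.** Let $k_1,\dots,k_4$ be $(1,0),(0,1),(1,1),(1,-1)$, and let $e_i=k_i/|k_i|$. Write the trace-free part of $-R$ as
$$s_1(e_1\otimes e_1-e_2\otimes e_2)+s_2(e_3\otimes e_3-e_4\otimes e_4).$$
Put $\varrho=(\delta^2+s_1^2+s_2^2)^{1/2}$. Choose $\chi\in C_c^\infty((\frac14,\frac34);[0,1])$ equal to $1$ on the time support of $R$. Define
$$a_{1,2}=\chi\sqrt{\varrho\pm s_1},\qquad a_{3,4}=\chi\sqrt{\varrho\pm s_2},\qquad T_i=a_i^2\,e_i\otimes e_i.$$
These functions are smooth, and $R+\sum_iT_i$ is a scalar multiple of $I$. Moreover, $\sum_i\|a_i\|_{L^2_{t,x}}^2$ is at most an absolute constant times $\|R\|_{L^1_{t,x}}+\delta$.

**Building blocks.** Let $\lambda$ and $m$ be large integers, and put $\kappa=m^\beta$. Below, constants may depend on $u,R,\delta,p,q$. They do not depend on $m$, and they depend on $\lambda$ only where indicated.

Fix $f\in C_c^\infty(0,1)$ with $\int(f''')^2=1$. Let $F$ be the $1$-periodic extension of $m^{-5/2}f(ms)$, $s\in[0,1]$. Set
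$$\Theta_i(x)=-(\lambda|k_i|)^{-3}F(\lambda k_i^\perp\cdot x),\qquad\varphi_i(x)=F'''(\lambda k_i^\perp\cdot x).$$
Then $\nabla^\perp\Delta\Theta_i=\varphi_ie_i$ and $e_i\cdot\nabla\varphi_i=0$.

Fix $G_1,\dots,G_4\in C_c^\infty(0,1)$ with disjoint supports and $\int G_i^2=1$. Let $g_i(t)$ be the $1$-periodic extension of $\kappa^{1/2}G_i(\kappa s)$, $s\in[0,1]$, evaluated at $s=\lambda t$. The $g_i$ have disjoint supports. For $1\le b<\infty$, with norms taken on $(0,1)$,
$$\|F^{(j)}\|_b\le Cm^{j-5/2-1/b},\qquad\|g_i\|_b\le C\kappa^{1/2-1/b},\qquad\|g_i'\|_1\le C\lambda\kappa^{1/2}.\tag{5.2}$$
Both $g_i^2$ and $\varphi_i^2$ have mean one. Taking periodic primitives, we can write
$$g_i^2-1=h_i',\qquad\varphi_i^2-1=e_i^\perp\cdot\nabla Q_i,\qquad\|h_i\|_\infty+\|Q_i\|_\infty\le C/\lambda.\tag{5.3}$$

**The perturbation.** Put $\Psi=\sum_ig_ia_i\Theta_i$, and define
$$w_0=\sum_ig_ia_i\varphi_ie_i,\qquad w_1=\nabla^\perp\Delta\Psi,\qquad w_2=-\sum_ih_i\,\mathbb P\operatorname{div}T_i,\qquad w=w_1+w_2.$$
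The field $w$ is divergence free and has zero mean. Also $w_1=\operatorname{div}S$, where $S=\nabla\nabla^\perp\Psi+(\nabla\nabla^\perp\Psi)^T$.

The terms of $w_1-w_0$ and of $S$ contain at most two derivatives of $F$. So (5.2) gives
$$\begin{aligned}
\|w_1-w_0\|_{L^2_{t,x}}&\le C_\lambda m^{-1},&\qquad\|w_0\|_{L^1_{t,x}}&\le C(m\kappa)^{-1/2},\\
\|\partial_tS\|_{L^1_{t,x}}&\le C_\lambda\kappa^{1/2}m^{-3/2},&\|w_1\|_{L^q_tW^{1,p}_x}&\le C_\lambda\kappa^{1/2-1/q}m^{3/2-1/p}.
\end{aligned}\tag{5.4}$$
For fixed $\lambda$, all four quantities tend to zero as $m\to\infty$, by $\beta<3$ and (5.1).

From (5.3), using integration by parts in $x$ and then in $t$ for the second estimate, we get
$$\|w_2\|_{L^\infty_tC^1_x}\le\frac C\lambda,\qquad\|w_0\|_{L^2_{t,x}}^2\le\sum_i\|a_i\|_{L^2_{t,x}}^2+\frac C\lambda.\tag{5.5}$$

**The new stress.** The mean-zero field
$$\operatorname{div}\big((\varphi_i^2-1)T_i\big)=(e_i^\perp\cdot\nabla Q_i)\,(e_i\cdot\nabla a_i^2)\,e_i$$
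has $H^{-1}$ norm at most $C/\lambda$. Its image $O_i$ under $\mathcal R$ therefore satisfies $\|O_i\|_{L^\infty_tL^2_x}\le C/\lambda$.

Since $w_0\otimes w_0=\sum_ig_i^2\varphi_i^2T_i$ and $\operatorname{div}(R+\sum_iT_i)\equiv0$, we have
$$\operatorname{div}(R+w_0\otimes w_0)+\partial_tw_2\equiv\operatorname{div}\sum_i\big(g_i^2O_i-h_i\partial_tT_i\big).$$
Thus $(u+w,R')$ is a Reynolds pair, with
$$R'=\partial_tS+u\otimes w+w\otimes u+(w\otimes w-w_0\otimes w_0)+\sum_i\big(g_i^2O_i-h_i\partial_tT_i\big).$$
By (5.3)–(5.5) and the bound on $O_i$,
$$\limsup_{m\to\infty}\big(\|R'\|_{L^1_{t,x}}+\|w\|_{L^q_tW^{1,p}_x}+\|w-w_0\|_{L^2_{t,x}}\big)\le C/\lambda.$$
Choosing first $\lambda$ and then $m$ large proves the lemma. ∎

To prove Theorem B, take a nonzero smooth divergence-free field $u_0$ with zero spatial mean, compactly supported in $(\frac14,\frac34)\times\mathbb T^2$. Together with $R_0=\mathcal R\partial_tu_0+u_0\otimes u_0$, it forms a Reynolds pair. Apply Lemma 9 repeatedly, with
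$$\delta_n=2^{-n-2}\|u_0\|_{L^q_tW^{1,p}_x},\qquad n\ge0.$$
The resulting velocities converge in $L^2_{t,x}\cap L^q_tW^{1,p}_x$, and the stresses tend to zero in $L^1_{t,x}$. The limit $u$ is therefore a weak solution supported in $[\frac14,\frac34]\times\mathbb T^2$. It has zero spatial mean, and
$$\|u-u_0\|_{L^q_tW^{1,p}_x}\le\tfrac12\|u_0\|_{L^q_tW^{1,p}_x}.$$
Hence $u\not\equiv0$ and $\omega\not\equiv0$. Both $\int|u|^2$ and $\int\omega^2/(1+\omega^2)$ vanish near $t=0$ and are positive on a set of times of positive measure. So $u$ does not conserve energy, and $\omega$ is not renormalized. ∎

## References

[BCK1] E. Bruè, M. Colombo, A. Kumar, *Flexibility of two-dimensional Euler flows with integrable vorticity*, arXiv:2408.07934.

[BCK2] E. Bruè, M. Colombo, A. Kumar, *Sharp nonuniqueness in the transport equation with Sobolev velocity field*, arXiv preprint (2024).

[CDL] G. Crippa, C. De Lellis, *Estimates and regularity results for the DiPerna–Lions flow*, J. Reine Angew. Math. 616 (2008).

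[CFLS] A. Cheskidov, M. C. Lopes Filho, H. J. Nussenzveig Lopes, R. Shvydkoy, *Energy conservation in two-dimensional incompressible ideal fluids*, Comm. Math. Phys. 348 (2016).

[CL] A. Cheskidov, X. Luo, *Sharp nonuniqueness for the Navier–Stokes equations*, Invent. Math. 229 (2022).

[CoS] R. Colombo, M. Sorella, *On the optimal uniqueness of signed solutions for the continuity equation with Sobolev velocity fields*, arXiv:2612.02149.

[CrS] G. Crippa, S. Spirito, *Renormalized solutions of the 2D Euler equations*, Comm. Math. Phys. 339 (2015).

[DL] R. J. DiPerna, P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989).

[DM] R. J. DiPerna, A. Majda, *Reduced Hausdorff dimension and concentration-cancellation for two-dimensional incompressible flow*, J. Amer. Math. Soc. 1 (1988).

[DuL] L. Du, X. Li, *Sharp non-uniqueness for the 2D hyper-dissipative Navier–Stokes equations*, arXiv:2407.06880.

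[E] G. L. Eyink, *Dissipation in turbulent solutions of 2D Euler equations*, Nonlinearity 14 (2001). Numbering refers to the arXiv version of October 2000.

[He] L. I. Hedberg, *On certain convolution inequalities*, Proc. Amer. Math. Soc. 36 (1972).

[Hu] L. Huysmans, *The sharp well-posedness threshold for transport and applications to fluid equations*, arXiv:2612.05928.

[LMN] M. C. Lopes Filho, A. L. Mazzucato, H. J. Nussenzveig Lopes, *Weak solutions, renormalized solutions and enstrophy defects in 2D turbulence*, Arch. Ration. Mech. Anal. 179 (2006).

[V] A. Vasseur, *Higher derivatives estimate for the 3D Navier–Stokes equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 27 (2010).

[Y] J. Yang, *Construction of maximal functions associated with skewed cylinders generated by incompressible flows and applications*, Ann. Inst. H. Poincaré Anal. Non Linéaire 39 (2022).
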